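# Non-flat path structures on closed three-manifolds: a global finite reduction and compactness of the automorphism group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Falbel, Mion-Mouton and Veloso reduce the Cartan bundle of a three-dimensional path structure to a finite group near a generic point of non-zero curvature. We prove a global theorem. If a smooth path structure on a closed connected three-manifold has non-zero curvature at a single point, then its automorphism group is compact, and its Cartan bundle has an invariant reduction to $(\mathbb Z/2)^2$ over the whole manifold. It follows that a torsion-free connection on a closed surface is projectively flat whenever its projective group is non-compact. We also correct and sharpen the local reduction theorem.

## 1. Introduction

All structures are $C^\infty$. A *path structure* on a three-manifold $M$ is a pair of line fields $(E^1,E^2)$ whose sum is a contact distribution. It determines a Cartan connection on a principal bundle $\pi:Y\to M$, whose structure group is the group $B$ of upper triangular matrices in $\mathrm{SL}(3,\mathbb R)$. The structure is *flat* if the curvature vanishes identically. We write $\operatorname{Aut}(M)$ for the group of diffeomorphisms preserving both line fields.

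### 1.1 Previous results

**Local results.** Tresse proved that a non-flat structure has at most three independent symmetries. Falbel, Mion-Mouton and Veloso [FMV2] refine this by constructing a canonical local reduction of $Y$ to $\mathbb Z/2$. Their theorem is stated at every point of non-zero curvature. Its proof applies on an open dense set of such points, and Example 3.1 shows that this restriction is necessary. The construction gives no control near the zeros of the curvature. For jet-determination of symmetries at arbitrary points, see Kruglikov and The [KT].

**Global results.** Closed path manifolds with a non-compact group of automorphisms have been classified when the group preserves more structure:

- Ghys [Gh] treats contact Anosov flows.
- Falbel, Mion-Mouton and Veloso [FMV1] treat groups preserving a contact form.
- Mion-Mouton [M1] treats partially hyperbolic automorphisms that preserve a smooth transverse line field and have no wandering points.

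In all these cases the path structure is flat. Mion-Mouton [M2, §1.2] poses the general case as the next problem, and constructs flat examples whose automorphisms preserve no volume and no transverse line field.

For parabolic geometries of real rank one on closed manifolds, a non-compact automorphism group forces flatness (Ferrand, Obata, Schoen, Webster, Frances; see [Fr]). This fails for many geometries of rank at least three [Er]. Path structures have rank two. For another rank-two geometry, conformal Lorentzian three-manifolds, Frances and Melnick [FM] prove flatness when the structure is analytic and has an essential connected group of automorphisms.

### 1.2 New results

**Theorem A.** *Let $M$ be a closed connected three-manifold with a path structure whose curvature is non-zero at some point. Then:*

1. *$\operatorname{Aut}(M)$ is a compact Lie group.*
2. *$Y$ has a smooth $\operatorname{Aut}(M)$-invariant reduction to $(\mathbb Z/2)^2$ over all of $M$.*

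We assume neither analyticity nor connectedness of the group, and we make no dynamical hypothesis. The curvature may vanish on open sets. The reduction is obtained by averaging, not by a local formula. The group $(\mathbb Z/2)^2$ is optimal (Remark 8.1), and compactness of $M$ is necessary (Example 3.1).

**Corollary B.** *Under the same hypotheses, $\operatorname{Aut}(M)$ preserves a Riemannian metric, its point stabilizers have order at most four, and non-zero infinitesimal automorphisms vanish nowhere. If $\dim\operatorname{Aut}(M)\ge3$, then the structure is homogeneous under $\mathrm{SU}(2)$.*

**Corollary C.** *Let $\nabla$ be a torsion-free connection on a closed connected surface. If $\nabla$ is not projectively flat, then its group of projective transformations is compact and preserves a connection projectively equivalent to $\nabla$.*

The projective Lichnerowicz problem has mainly been studied for Levi-Civita connections [Ma, Ze, Mo]; see the survey [Me]. Corollary C needs no metric. To my knowledge, Theorem A and both corollaries are new.

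We also give the correct pointwise form of the local theorem.

**Proposition D.** *Let $x$ be a point of non-zero curvature of any path structure. There are a neighbourhood of $x$ and a smooth surface in it such that, near each point off that surface, $Y$ has a canonical reduction to $\mathbb Z/2$. In general the surface cannot be omitted.*

### 1.3 Method

Suppose the automorphism group is non-compact. It then moves a small ball in the non-flat region to infinitely many disjoint positions. We estimate in two ways the volume of the frames over this ball that return to a fixed compact set after a diagonal rescaling (§§4–5). The two estimates are compatible only if the curvature has a nilpotent infinitesimal symmetry. This leaves one very special case (§6), which a divergence argument settles (§7).

Rescaling frames by "holonomy sequences" is a standard device; see [Fr, FM]. The counting argument in Lemma 4.1 is Yomdin's method [Yo]. The spaces $\mathfrak k_y$ below are versions of the Killing generators of Nomizu and Gromov. The normalization in §3 is a variant of the one in [FMV2].

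## 2. The Cartan bundle

Let $\mathfrak g=\mathfrak{sl}(3,\mathbb R)$. In terms of matrix units, put
$$X_1=E_{21},\quad X_2=E_{32},\quad X_0=E_{31},\qquad Z_1=E_{12},\quad Z_2=E_{23},\quad Z_0=E_{13},$$
$$H_1=E_{11}-E_{22},\qquad H_2=E_{22}-E_{33},\qquad H_0=H_1+H_2.$$
Write $B=DN$, with $D$ diagonal and $N$ unipotent. Let $a(\alpha,\beta)=\operatorname{diag}(a_1,a_2,a_3)\in D$ be defined by $a_1/a_2=\alpha$ and $a_2/a_3=\beta$.

We use Cartan's theorem in the following form ([IL, §8.6], [FMV2, §2 and Appendix]). There is a canonical $\mathfrak g$-valued Cartan connection $\varpi$ on $Y$. Put $\omega^1=\varpi_{21}$, $\omega^2=\varpi_{32}$ and $\omega^0=\varpi_{31}$. Then
$$d\varpi+\varpi\wedge\varpi=Q\,\omega^0\wedge\omega^1\,Z_1+Q^*\,\omega^0\wedge\omega^2\,Z_2+(U_1\omega^1+U_2\omega^2)\wedge\omega^0\,Z_0 .$$
The structure is flat exactly when $Q=Q^*=0$. Interchanging $E^1$ and $E^2$ interchanges the roles of $Q$ and $Q^*$. These two functions are called $Q^2$ and $Q^1$ in [FMV2]; here, numerical superscripts on $Q$ denote powers.

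We identify $\xi\in\mathfrak g$ with the vector field $\varpi^{-1}(\xi)$. Then $X_1$ and $X_2$ project onto the directions $E^1$ and $E^2$, and $(R_b)_*\xi=b^{-1}\xi b$ for $b\in B$. With two exceptions, the brackets of the basis fields are the matrix brackets. In particular,
$$\begin{gathered}
[X_2,X_1]=X_0,\quad [Z_1,Z_2]=Z_0,\quad [Z_i,X_i]=H_i,\quad [Z_1,X_2]=[Z_2,X_1]=0,\\
[Z_1,X_0]=-X_2,\quad [Z_2,X_0]=X_1,\quad [Z_0,X_1]=-Z_2,\quad [Z_0,X_2]=Z_1 .
\end{gathered}$$
The Jacobi identity for $X_0,X_1,X_2$ gives $U_1=-X_2Q$, $U_2=X_1Q^*$ and $X_2^2Q=-X_1^2Q^*$. The two exceptions are therefore
$$[X_1,X_0]=QZ_1+(X_2Q)Z_0,\qquad [X_2,X_0]=Q^*Z_2-(X_1Q^*)Z_0. \tag{2.1}$$

### Weights

A function $u$ on $Y$ has *weight* $(m,n)$ if
$$u(y\,a(\alpha,\beta))=\alpha^{-m}\beta^{-n}u(y).$$
In that case $H_1u=(n-2m)u$ and $H_2u=(m-2n)u$. The fields $X_1,X_2,X_0$ add $(1,0),(0,1),(1,1)$ to the weight, and $Z_1,Z_2,Z_0$ subtract the same amounts. The functions $Q$ and $Q^*$ are $N$-invariant, of weights $(3,1)$ and $(1,3)$.

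Write $Q_i=X_iQ$ and $Q_{ij}=X_iX_jQ$. Then $Q_{21}=Q_{12}+Q_0$ and $Q_{10}=Q_{01}$. The brackets give the following derivatives.

| $u$ | weight | $Z_1u$ | $Z_2u$ | $Z_0u$ |
|---|---|---|---|---|
| $Q_1$ | $(4,1)$ | $-5Q$ | $0$ | $0$ |
| $Q_2$ | $(3,2)$ | $0$ | $Q$ | $0$ |
| $Q_0$ | $(4,2)$ | $-Q_2$ | $Q_1$ | $-4Q$ |
| $Q_{21}$ | $(4,2)$ | $-5Q_2$ | $2Q_1$ | $-5Q$ |
| $Q_{02}$ | $(4,3)$ | $-Q_{22}$ | $Q_{21}$ | $-5Q_2$ |

Put $Y^\times=\{Q\ne0\}$ and $M^\times=\pi(Y^\times)$. We will use that
$$Q^*=0\text{ on }Y^\times\quad\Longrightarrow\quad [X_2,X_0]=0\ \text{ and }\ Q_{22}=0\text{ on }Y^\times. \tag{2.2}$$

### Automorphisms

Let $\Gamma=\operatorname{Aut}(M)$. It acts on $Y$, commuting with $B$ and preserving $\varpi$. Give $Y$ the Riemannian metric for which $X_i,Z_i,H_1,H_2$ are orthonormal. Its volume $\operatorname{Vol}$ is invariant under $\Gamma$. It is also invariant under $B$, since $\det\operatorname{Ad}_b=1$ on $\mathfrak g$.

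When $M$ is connected, $\Gamma$ is a Lie group acting freely and properly on $Y$. This is the standard theorem on automorphisms of a parallelism [Ko, Theorem I.3.2], together with the properness of isometric actions. Possible disconnectedness of $Y$ is harmless, because $B$ permutes its finitely many components transitively.

### Formal Killing vectors

Let $\mathcal I$ consist of $Q$ and all its iterated derivatives along the basis fields. Every element of $\mathcal I$ is $\Gamma$-invariant and has a weight. Define
$$\mathfrak k_y=\{\xi\in\mathfrak g:\ (\xi u)(y)=0\text{ for all }u\in\mathcal I\}.$$
Let $[\xi,\eta]_y\in\mathfrak g$ denote the value at $y$ of the bracket of the constant fields $\xi$ and $\eta$.

**Lemma 2.1.**

1. *$\mathfrak k_{yb}=b^{-1}\mathfrak k_yb$ for $b\in B$.*
2. *$\mathfrak k_y$ is closed under $[\cdot,\cdot]_y$.*
3. *Let $y(t)$ be a $C^1$ curve with $y(0)=y$ and $\varpi(\dot y(0))=\eta$. Let $\xi(t)\in\mathfrak k_{y(t)}$ be $C^1$. Then $\dot\xi(0)+[\eta,\xi(0)]_y\in\mathfrak k_y$.*

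*Proof.* The linear span of $\mathcal I$ is stable under right translations and under constant fields. This gives (1) and (2). For (3), differentiate $(\xi(t)u)(y(t))=0$ at $t=0$, and subtract $\xi(0)(\eta u)(y)=0$. ∎

## 3. Local reductions

*Proof of Proposition D.* We may assume $x\in M^\times$. By the table, each $N$-orbit in $Y^\times$ meets
$$Y_D=\{y\in Y^\times:\ Q_1=Q_2=Q_{21}=0\}$$
exactly once, and transversally: normalize $Q_1$ with $Z_1$, then $Q_2$ with $Z_2$, then $Q_{21}$ with $Z_0$. So $Y_D$ is a canonical principal $D$-bundle over $M^\times$.

Consider the six functions $X_iv$ with $i\in\{0,1\}$ and $v\in\{Q_1,Q_2,Q_{21}\}$. Each has a weight $(m,n)$ with $m\ne3n$. For each of these functions $u$, put
$$O_u=\pi(Y_D\cap\{u\ne0\}),\qquad Y_u=\{y\in Y_D:\ Q=1,\ |u|=1\}.$$
Then $Y_u\to O_u$ is a principal bundle with group $\{a(1,1),a(-1,-1)\}\cong\mathbb Z/2$. It is preserved by all local automorphisms.

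At a point of $Y_D$ where all six functions vanish, $X_0$ and $X_1$ are tangent to $Y_D$. Applying (2.1) to $Q_1$ gives
$$X_1Q_{01}-X_0Q_{11}=-5Q^2\neq0 .$$
So one of $Q_{01},Q_{11}$ has non-zero differential on $Y_D$ at that point. Its zero set is $D$-invariant. Hence $M^\times\setminus\bigcup_u O_u$ is locally contained in a smooth surface. The following example proves the last assertion. ∎

**Example 3.1.** The equation $y''=F(x,y,y')$ defines the path structure spanned by $\partial_x+p\partial_y+F\partial_p$ and $\partial_p$. Classically, one of its two curvature functions is a nowhere-zero multiple of $\partial_p^4F$ [IL, §8.6].

Take $F=p^4$ on $\mathbb R^3$. The curvature vanishes nowhere. The structure is invariant under translations in $x$ and $y$, and under
$$(x,y,p)\mapsto(\lambda^3x,\lambda^2y,\lambda^{-1}p).$$
So each point of the surface $\{p=0\}$ has a stabilizer that acts on its tangent space through an infinite group. No invariant reduction to a finite group exists near such a point.

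This structure has three independent symmetries. It is not locally homogeneous along $\{p=0\}$, since generic points have finite stabilizers. Thus both Theorem 1.1 and Corollary 1.2 of the arXiv version of [FMV2] need a genericity hypothesis.

Since $Y_u\to O_u$ has finite fibres and $\Gamma$ acts properly on $Y$, we also obtain:

**Lemma 3.2.** *If $M$ is connected, then $\Gamma$ acts properly on each $O_u$. The union of these open sets is dense in $M^\times$.*

## 4. An upper bound for returning frames

We write $A\lesssim A'$ for an inequality up to a positive constant independent of the varying parameters.

**Lemma 4.1.** *Fix a smooth map $u=(u_1,u_2,u_3):Y\to\mathbb R^3$, a compact set $C\subset Y$ and $\varepsilon>0$. For all $\delta>0$ and all Borel sets $A\subset\mathbb R^3$,*
$$\operatorname{Vol}\{y\in C:\ u(y)\in A,\ |du_1\wedge du_2\wedge du_3|\ge\delta\}\lesssim\delta^{-1-\varepsilon}|A|.$$

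*Proof.* The set shrinks as $\delta$ grows and is empty for large $\delta$, so we may assume $\delta$ is small. Cover $C$ by finitely many coordinate cubes. At each point of the set, some $3\times3$ minor of $du$ has absolute value $\gtrsim\delta$. Freeze the other five coordinates. By Fubini's theorem and the area formula, it suffices to prove the following claim.

*Let $g:[-1,2]^3\to\mathbb R^3$ range over a family bounded in every $C^k$ norm. Then, uniformly in $g$ and $v$, there are $\lesssim\delta^{-\varepsilon}$ points $z\in[0,1]^3$ with $g(z)=v$ and $|\det dg(z)|\ge\delta$.*

At such a point, $L_z=dg(z)^{-1}$ has norm $\lesssim\delta^{-1}$. For small $\delta$ we therefore have $\|I-L_z\,dg\|\le1/4$ on the closed ball $\bar B(z,2\delta^2)$, and $g$ is injective there. So the balls $\bar B(z,\delta^2)$ around distinct such points are disjoint.

Fix an integer $k\ge\max(2,12/\varepsilon)$. Divide $[0,1]^3$ into $\lesssim\delta^{-12/k}$ cubes of side at most $\delta^{4/k}$. Let $P$ be the Taylor polynomial of $g$ of degree $k$ at the centre of one cube. On the $\delta^2$-neighbourhood of that cube,
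$$|g-P|+\|dg-dP\|\lesssim\delta^4 .$$

Suppose $z$ lies in this cube. For small $\delta$, the map $z'\mapsto z'-L_z(P(z')-v)$ has derivative of norm at most $1/2$ on $\bar B(z,\delta^2)$, and it moves $z$ by $O(\delta^3)$. It therefore has a fixed point in that ball, which is a non-degenerate solution of $P=v$. By Bézout's theorem there are at most $k^3$ such solutions. Each cube thus contains at most $k^3$ points $z$, which proves the claim. ∎

Put
$$\mathfrak s=\langle X_0,X_2,Z_1\rangle .$$
For $V,C\subset Y$, $f\in\Gamma$ and $\alpha,\beta>0$, define
$$R(V,C;f,\alpha,\beta)=\{y\in V:\ f(y)\,a(\alpha,\beta)\in C\}.$$

**Proposition 4.2.** *Let $V,C\subset Y$ be compact, and suppose that $\mathfrak k_y\cap\mathfrak s=0$ for all $y\in V$. Then*
$$\operatorname{Vol}R(V,C;f,\alpha,\beta)\lesssim\alpha^{1/4}\beta^2$$
*uniformly for $f\in\Gamma$, $\alpha\ge1$ and $\alpha^{-4}\le\beta\le1$.*

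*Proof.* After covering $V$ by finitely many compact pieces, we may assume that there are $u_1,u_2,u_3\in\mathcal I$ such that
$$J=du_1\wedge du_2\wedge du_3\,(X_0,X_2,Z_1)$$
does not vanish on $V$. Let $u_i$ have weight $(m_i,n_i)$. Then $J$ is $\Gamma$-invariant, of weight $\sum_i(m_i,n_i)+(0,2)$.

Put $\chi_i=\alpha^{-m_i}\beta^{-n_i}$ and $\chi=\chi_1\chi_2\chi_3$. On $f(V)\,a(\alpha,\beta)$ we have
$$|u_i|\lesssim\chi_i,\qquad |J|\ge\delta:=\chi\beta^{-2}\min_V|J| .$$
The map $y\mapsto f(y)\,a(\alpha,\beta)$ preserves $\operatorname{Vol}$. Lemma 4.1 therefore gives
$$\operatorname{Vol}R(V,C;f,\alpha,\beta)\lesssim\delta^{-1-\varepsilon}\chi\lesssim\beta^2\delta^{-\varepsilon}.$$
In the stated range of $(\alpha,\beta)$ we have $\delta\gtrsim\alpha^{-L}$ for a fixed $L>0$. Take $\varepsilon=1/(4L)$. ∎

## 5. A lower bound for returning frames

In this section $M$ is closed and connected.

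**Proposition 5.1.** *Suppose $\Gamma$ is not compact. Then $Q^*=0$ on $Y^\times$. Moreover, let $O\subset M^\times$ be non-empty and open. Then there are compact sets $V\subset\pi^{-1}(O)$ and $C\subset Y$, and sequences $f_k\in\Gamma$, $\alpha_k\to\infty$ and $\beta_k\in[\alpha_k^{-4},1]$, such that*
$$\operatorname{Vol}R(V,C;f_k,\alpha_k,\beta_k)\gtrsim\alpha_k^{1/2}\beta_k^2 .$$

Let $B^\circ$ be the identity component of $B$. Then $\bar M=Y/B^\circ$ is a fourfold cover of $M$ on which $\Gamma$ acts. Since $B^\circ$ is contractible, there is a smooth section $\tau:\bar M\to Y$. Let $(e_i)$ be the frame dual to $(\tau^*\omega^i)$, and let $\operatorname{vol}$ be the associated volume on $\bar M$.

For $f\in\Gamma$, define $b_f:\bar M\to B^\circ$ by
$$\tau(f(x))=f(\tau(x))\,b_f(x),\qquad b_f=\exp(z_2Z_2+z_0Z_0)\exp(z_1Z_1)\,a(\alpha,\beta). \tag{5.1}$$
Here $z_0,z_1,z_2$ and $\alpha,\beta>0$ are smooth functions on $\bar M$ that depend on $f$. We have
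$$f^*\tau^*\varpi=b_f^{-1}(\tau^*\varpi)b_f+b_f^{-1}db_f. \tag{5.2}$$
It follows that $f_*e_1=\alpha e_1$, $f_*e_2=\beta e_2$ and $f^*\operatorname{vol}=\alpha^2\beta^2\operatorname{vol}$. Since $Q$ and $Q^*$ are bounded on $\tau(\bar M)$, equation (5.1) gives, uniformly in $f$,
$$\alpha^3\beta\gtrsim|Q\circ\tau|,\qquad \alpha\beta^3\gtrsim|Q^*\circ\tau|. \tag{5.3}$$

**Lemma 5.2.** *There is $L_0\geq 1$ such that, uniformly for $f\in\Gamma$ and $L\ge2L_0$,*
$$\operatorname{vol}\{|z_1|>\max(L,L_0\alpha)\}+\operatorname{vol}\{|z_2|>\max(L,L_0\beta)\}\lesssim 1/L .$$

*Proof.* Write $z=z_1$, and let a prime denote differentiation along $e_1$. The upper left $2\times2$ block of $\tau^*\varpi(e_1)$ has the form $\begin{pmatrix}r_1&v\\1&r_2\end{pmatrix}$. Put $r=r_1-r_2$. Evaluating this block of (5.2) on $e_1$ gives
$$z'-z^2+rz+v=\alpha^2\,(v\circ f),\qquad (\log\alpha)'-2z+r=\alpha\,(r\circ f).$$
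The functions $r$ and $v$ are bounded and do not depend on $f$. So, for $L_0$ large, on the open set $S=\{z>L_0\max(1,\alpha)\}$ we have
$$\tfrac34\le-(1/z)'\le\tfrac54,\qquad(\log\alpha)'\ge\tfrac32z .$$
In particular $z$ increases and $z/\alpha$ decreases along $e_1$ in $S$.

Let $I$ be an orbit segment of $e_1$ of length at most one. Let $J$ be a component of $I\cap S$ that contains a point with $z>L$. Unless $J$ starts at the initial point of $I$, we have $z=L_0$ at its initial point, because $z/\alpha$ is decreasing. In that case $|J|\ge 2/(5L_0)$. So the number of such components is bounded. Within each of them, $\{z>L\}$ has length at most $4/(3L)$.

Negative values of $z$ are handled by reversing both the time and the sign of $z$. Integrating over finitely many flow boxes proves the estimate for $z_1$. The estimate for $z_2$ follows in the same way from $e_2$ and the lower right block. ∎

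*Proof of Proposition 5.1.*

**Step 1: a wandering ball.** Choose a closed ball $K\subset\bar M$ whose image in $M$ lies in $O\cap O_u$ for some $u$. By Lemma 3.2, the set $\{f:f(K)\cap K\ne\emptyset\}$ is relatively compact in $\Gamma$. Since $\Gamma$ is not compact, we can inductively choose $f_k\in\Gamma$ such that the sets $f_k(K)$ are pairwise disjoint. Then, for $f=f_k$,
$$\int_K\alpha^2\beta^2\,d\operatorname{vol}=\operatorname{vol}f_k(K)\longrightarrow0. \tag{5.4}$$
If $QQ^*$ were non-zero somewhere, we could take $O$ inside the set where this happens. Then (5.3) would give $\alpha\beta\gtrsim1$ on $K$, contradicting (5.4). This proves the first assertion.

From now on $f=f_k$ with $k$ large, and all constants are independent of $k$.

**Step 2: a set of controlled points.** By (5.4), there are $\eta_k\to0$ such that $\alpha\beta\le\eta_k$ on $K$, outside a set whose volume tends to zero. Wherever this inequality holds, (5.3) gives $\alpha^2\gtrsim1/\eta_k$, and hence $\alpha^{-4}\le\beta\le1$.

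By Lemma 5.2, there are a constant $L_1$ and a Borel set $G\subset K$ of volume at least $\frac12\operatorname{vol}K$ on which
$$\alpha\beta\le\eta_k,\quad\alpha\ge2,\quad\alpha^{-4}\le\beta\le1,\quad|z_1|\le L_0\alpha,\quad|z_2|\le L_1 .$$
Partition $G$ according to the conditions $2^i\le\alpha<2^{i+1}$ and $2^{-j}\le\beta<2^{1-j}$. Only $i\ge1$ and $0\le j\le4i+5$ occur. Since $\sum_i(4i+6)i^{-3}<\infty$, some piece $G'$ satisfies $\operatorname{vol}G'\gtrsim i^{-3}$. For this piece put
$$\bar\alpha=2^i,\qquad\bar\beta=2^{-j},\qquad\bar a=a(\bar\alpha,\bar\beta).$$

**Step 3: thickening in the fibres.** Let $S\subset Y$ be the set of points
$$\tau(f(x))\exp\!\Big(\frac{t_1-z_1(x)}{\alpha(x)}Z_1\Big)\exp(t_2Z_2+t_0Z_0)\,d,$$
where $x\in G'$, $|t_0|,|t_1|,|t_2|\le1$ and $d\in a([1,2]\times[1,2])$. This set lies in a compact set $C_0$ independent of $k$. In these product coordinates $\operatorname{Vol}$ has a positive smooth density. Hence
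$$\operatorname{Vol}S\gtrsim\bar\alpha^{-1}\operatorname{vol}f(G')\gtrsim i^{-3}\bar\alpha\bar\beta^2 .$$

By (5.1), the corresponding point of $f^{-1}(S)\,\bar a^{-1}$ is
$$\tau(x)\exp(z_2Z_2+z_0Z_0)\exp(t_1Z_1)\exp(\beta t_2Z_2+\alpha\beta t_0Z_0)\,a(\alpha/\bar\alpha,\beta/\bar\beta)\,d .$$
All coefficients here are bounded, except possibly $z_0$. The subgroup $\exp(\mathbb RZ_0)$ is normal in $B$. So there is a compact set $V_0\subset\pi^{-1}(O)$, independent of $k$, with
$$f^{-1}(S)\,\bar a^{-1}\subset\bigcup_{l\in\mathbb Z}V_0\exp(lZ_0).$$
Put $S_l=\{y\in V_0:\ f(y)\exp(lZ_0)\,\bar a\in C_0\}$. Then $\sum_l\operatorname{Vol}S_l\ge\operatorname{Vol}S$. So for some $l$,
$$\operatorname{Vol}S_l\gtrsim(1+|l|)^{-2}\,i^{-3}\,\bar\alpha\bar\beta^2. \tag{5.5}$$

**Step 4: removing the factor $\exp(lZ_0)$.** Let $\varphi^t$ be the local flow of $X_0$. Fix $s_0\in(0,1]$ such that, for $|t|\le s_0$, the map $\varphi^t$ is defined near $V_0$ and sends $V_0$ into $\pi^{-1}(O)$. Choose $s=\pm s_0$ with $ls\le0$, and put
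$$\lambda=(1-ls)^{-1}=(1+|l|s_0)^{-1}\le1 .$$
We claim that, for $y\in V_0$,
$$\varphi^s(y)\exp(l\lambda Z_0)\,a(\lambda,\lambda)=\varphi^{\lambda s}\big(y\exp(lZ_0)\big). \tag{5.6}$$
To see this, for $t$ between $0$ and $s$ put
$$b(t)=\begin{pmatrix}(1-lt)^{-1}&0&l\\0&1&0\\0&0&1-lt\end{pmatrix}.$$
The curve $\varphi^t(y)\,b(t)$ starts at $y\exp(lZ_0)$ and ends at the left side of (5.6). Its velocity is $b^{-1}X_0b+b^{-1}\dot b=(1-lt)^{-2}X_0$, and $\int_0^s(1-lt)^{-2}dt=\lambda s$. This proves (5.6).

Define
$$V=\{\varphi^t(y)\exp(t'Z_0):\ y\in V_0,\ |t|\le s_0,\ |t'|\le1/s_0\},$$
and let $C$ be a compact neighbourhood of $C_0$. Put $\alpha_k=\lambda\bar\alpha$ and $\beta_k=\lambda\bar\beta$. The set $S'=\varphi^s(S_l)\exp(l\lambda Z_0)$ lies in $V$. By (5.6),
$$f(S')\,a(\alpha_k,\beta_k)=\varphi^{\bar\alpha\bar\beta\lambda s}\big(f(S_l)\exp(lZ_0)\,\bar a\big).$$
This set lies in $C$ for large $k$, since $\bar\alpha\bar\beta\le\eta_k$. The Jacobians of $\varphi^{\pm s_0}$ are bounded below on $V_0$. So (5.5) gives
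$$\operatorname{Vol}S'\gtrsim\lambda^2i^{-3}\bar\alpha\bar\beta^2\gtrsim\bar\alpha^{1/2}\beta_k^2\ge\alpha_k^{1/2}\beta_k^2 .$$

Finally, $|Q|$ is bounded below on $V$ and bounded above on $C$, and $S'\neq\emptyset$. Hence $\alpha_k^3\beta_k\gtrsim1$. Together with $\alpha_k\beta_k\le\eta_k$, this gives $\alpha_k\to\infty$ and $\alpha_k^{-4}\le\beta_k\le1$ for large $k$. ∎

## 6. Killing vectors in $\mathfrak s$

**Proposition 6.1.** *Suppose that $Q^*=0$ on $Y^\times$, and that $\{y\in Y^\times:\mathfrak k_y\cap\mathfrak s\ne0\}$ projects onto a dense subset of $M^\times$. Then $X_2\in\mathfrak k_y$ for every $y\in Y_D$.*

*Proof.* The set $\{y\in Y_D:X_2\notin\mathfrak k_y\}$ is open and $D$-invariant. Suppose that its projection $O$ is non-empty.

**Step 1: a normal form.** We first show that
$$\mathfrak k_y\cap\langle X_2,Z_1\rangle=0\qquad\text{for all }y\in\pi^{-1}(O). \tag{6.1}$$
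Since $Z_1Q_1=-5Q$, we have $Z_1\notin\mathfrak k_y$. Suppose $X_2+cZ_1\in\mathfrak k_y$. Then $X_2\in\mathfrak k_{y'}$ for $y'=y\exp(cZ_0)$. The group $\exp(\mathbb RZ_1)$ fixes $X_2$, so we can move $y'$ to arrange also $Q_1(y')=0$. At this point $X_2$ kills $Q$ and $Q_1$, so $y'\in Y_D$. This contradicts the definition of $O$ and proves (6.1).

Thus, over each point of a dense subset of $O$, some $\mathfrak k_y$ contains a vector $X_0+cZ_1+c'X_2$. Replacing $y$ by $y\exp(-c'Z_1)$ makes $c'=0$.

**Step 2: a differentiable choice.** Shrink $O$ so that $\dim\mathfrak k_y$ is constant over it and $Y$ has a smooth section $\tau$ there. Then $\Phi(x)=\mathfrak k_{\tau(x)}$ is a smooth map from $O$ to a Grassmannian of $\mathfrak g$.

Let $\mathcal A$ be the set of subspaces that contain $b(X_0+cZ_1)b^{-1}$ for some $(b,c)\in B\times\mathbb R$. This set is semialgebraic. By semialgebraic choice and $C^1$ cell decomposition [vdD, Chapters 6–7], it is a finite union of locally closed $C^1$ submanifolds, on each of which $(b,c)$ can be chosen as a $C^1$ function.

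The set $\Phi^{-1}(\mathcal A)$ is dense in $O$. So the preimage of one of these submanifolds is somewhere dense. Being locally closed, it contains a non-empty open set. Over that set we obtain a $C^1$ section $y(x)$ and a $C^1$ function $c(x)$ such that
$$\xi=X_0+c(x)Z_1\in\mathfrak k_{y(x)} .$$

**Step 3: a contradiction.** Fix a point $y$ of this section. The operator $T=[\,\cdot\,,\xi]_y$ preserves $\mathfrak k_y$ and kills $\xi$. We compute modulo $\xi$. By (2.1) and (2.2),
$$\begin{gathered}
TX_1=QZ_1+Q_2Z_0-cH_1,\qquad TX_2=0,\qquad TH_1=3cZ_1,\qquad TH_2=0,\\
TZ_1=-X_2,\qquad TZ_2=X_1-cZ_0,\qquad TZ_0=H_1+H_2 .
\end{gathered}$$
Applying $T$ and using (6.1), we find
$$h_1H_1+h_2H_2+g'Z_1+r'X_2\in\mathfrak k_y\quad\Longrightarrow\quad ch_1=g'=0. \tag{6.2}$$

The section has a tangent vector over $E^1$ of the form
$$\eta=X_1+b_1H_1+b_2H_2-rZ_1+sZ_2+tZ_0 .$$
Let $\dot c$ be the derivative of $c$ along $\eta$, and put $g=Q+\dot c+3cb_1$. By Lemma 2.1, $\mathfrak k_y$ contains $\zeta=\dot cZ_1+T\eta$ and all its images under powers of $T$. Explicitly,
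$$\begin{aligned}
\zeta&=sX_1+(Q_2-sc)Z_0+(t-c)H_1+tH_2+gZ_1+rX_2,\\
T\zeta&=sQ_2Z_0+(Q_2-2sc)H_1+(Q_2-sc)H_2+\big(sQ+3c(t-c)\big)Z_1-gX_2 .
\end{aligned}$$

*Suppose $c\ne0$ at some point*, and work at that point. The vector $T^2\zeta$ has the form required in (6.2), with $h_1=sQ_2$. So $sQ_2=0$. Now (6.2) applies to $T\zeta$ and gives $Q_2=2sc$. Hence $s=Q_2=0$. Then (6.2) applies to $\zeta$ and gives $\zeta=cH_2+rX_2$. But then $0=\zeta Q=cQ$, a contradiction.

*Suppose $c\equiv0$.* Then $g=Q$, and $0=(T\zeta)Q=-5QQ_2$. So $Q_2=0$ and $T\zeta=sQZ_1-QX_2$. This contradicts (6.1). ∎

## 7. The remaining case

**Proposition 7.1.** *Let $M$ be closed and connected, with $M^\times\neq\emptyset$. Suppose that $Q^*=0$ on $Y^\times$ and that $X_2\in\mathfrak k_y$ for all $y\in Y_D$. Then $\Gamma$ is compact.*

The guiding example is $y''=(xy'-y)^3$, with its invariant area form and radial vector field. The proof reconstructs these two objects and does not use any classification.

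*Proof.* **Step 1: $Q_0\neq0$ on $Y_D$.** On $Y_D$ we have
$$Q_{12}=-Q_0,\qquad Q_{02}=X_2Q_0=0,\qquad X_1Q_{21}=X_2Q_{11}-Q_{01}=-Q_{01}.$$
Put
$$\rho=\frac{Q_{11}}{5Q},\qquad\kappa=\frac{Q_0}{Q},\qquad\sigma=\frac{Q_{01}}{5Q},\qquad \bar X=X_1+\rho Z_1+\kappa Z_2-\sigma Z_0 .$$
By the table, $\bar X$ kills $Q_1,Q_2,Q_{21}$ along $Y_D$, so it is tangent to $Y_D$. Let a dot denote differentiation along $\bar X$. The table also gives $\dot Q=0$ and $\dot Q_0=9\sigma Q$. Hence $\dot\kappa=9\sigma$.

Lemma 2.1(3), applied to $X_2$ along $\bar X$, gives
$$\xi=X_0-\kappa H_2+\sigma Z_1\in\mathfrak k_y .$$
We apply the lemma again, to $\xi$. The pointwise brackets are
$$\begin{aligned}
[\bar X,X_0]_y&=QZ_1-\rho X_2+\kappa X_1-\sigma H_0,\\
[\bar X,H_2]_y&=-X_1+\rho Z_1-2\kappa Z_2+\sigma Z_0,\\
[\bar X,Z_1]_y&=-H_1-\kappa Z_0 .
\end{aligned}$$
Therefore $\mathfrak k_y$ contains
$$\dot\xi+[\bar X,\xi]_y=2\kappa\bar X-\rho X_2-2\sigma(H_1+5H_2)+(Q-3\kappa\rho+\dot\sigma)Z_1 .$$
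Applying this vector to $Q_0$ and to $Q_1$ gives
$$30\,\sigma Q_0=0,\qquad 3\kappa\rho=Q+\dot\sigma .$$
If $\sigma\neq0$ on an open subset of $Y_D$, then $\kappa=0$ there, which contradicts $\dot\kappa=9\sigma$. So $\sigma\equiv0$ and $3\kappa\rho=Q$. Thus, on $Y_D$,
$$Q_0\ne0,\qquad\dot Q_0=0,\qquad\rho=\frac{Q^2}{3Q_0},\qquad X_0-\kappa H_2\in\mathfrak k_y. \tag{7.1}$$

**Step 2: identities on $Y^\times$.** We use the following principle: a function on $Y^\times$ that is killed by $Z_1$ and $Z_2$ is $N$-invariant, so it vanishes identically if it vanishes on $Y_D$. With the table and (2.2), this first gives
$$Q^2Q_{02}-QQ_2Q_{21}+Q_2^2Q_1=0. \tag{7.2}$$
Define
$$W=Q_0-\frac45Q_{21}+\frac35\frac{Q_2}{Q}Q_1=Q_0-\frac15Q_{21}-\frac35\frac{Q}{Q_2}Q_{02}. \tag{7.3}$$
The second equality holds where $Q_2\ne0$, by (7.2). The table shows that $W$ is $N$-invariant, of weight $(4,2)$. It equals $Q_0$ on $Y_D$, so it vanishes nowhere on $Y^\times$. Since $H_2W=0$, the principle also gives $X_2W=0$.

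Put $w=|W|^{-1/6}$, $w_i=X_iw$ and $w_{11}=X_1w_1$. Then $H_1w=w$, and
$$Z_1w_1=w,\quad Z_2w_1=0,\quad Z_1w_0=0,\quad Z_2w_0=w_1,\quad Z_1w_{11}=Z_2w_{11}=0 .$$
On $Y_D$, (7.1) gives $w_1=w_0=0$, and then $0=\bar Xw_1=w_{11}+\rho w$. The principle now gives, in this order,
$$wQ_1+5w_1Q=0, \tag{7.4}$$
$$wQ_{12}+4w_1Q_2+w_0Q=-wW, \tag{7.5}$$
$$w_{11}=-\frac{Q^2w}{3W}=\pm\tfrac13(Qw^5)^2w^{-3}. \tag{7.6}$$

**Step 3: propagation to all of $Y$.** By (2.2), the identities
$$X_2Q_2=0,\qquad X_2Q_0=Q_{02},\qquad X_2Q_{21}=2Q_{02},\qquad X_2Q_{02}=0$$
hold on $Y^\times$. They hold on its closure by continuity, and trivially elsewhere. Together with the table, they show that the sets
$$\Omega_1=\{(Q,Q_2)\ne(0,0)\},\qquad\Omega_0=\{Q=Q_1=Q_2=Q_{21}=Q_{02}=0,\ Q_0\ne0\}$$
are invariant under $B$ and under the flow of $X_2$.

The second formula in (7.3) extends $W$ smoothly to $\Omega_1$, in which $Y^\times$ is dense. Every $X_2$-orbit in $\Omega_1$ meets $Y^\times$, and $X_2W=0$. So $W\ne0$ on $\Omega_1$, and (7.4)–(7.6) hold there.

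Use the first formula of (7.3) where $|Q_2|\le|Q|$, and the second elsewhere. This shows that $W$ is bounded on the intersection of $\Omega_1$ with any compact subset of $Y$. It also shows that $W$ extends continuously to $\Omega_0$, with value $Q_0$.

We claim that $\Omega=\Omega_0\cup\Omega_1$ is invariant under the flow of $X_1$. Let $\gamma:I\to Y$ be an integral curve of $X_1$. Let $J$ be a component of $\gamma^{-1}(\Omega_1)$ with an endpoint $t_0\in I$. Then $Q=Q_2=0$ at $\gamma(t_0)$.

By (7.4), $Qw^5$ is constant on $J$. Near $t_0$, the function $W$ is bounded, so $w$ is bounded away from zero. By (7.6), $w_{11}$ is then bounded. So $w$ and $w_1$ have finite limits at $t_0$, and $W$ has a non-zero limit $W_*$. It follows that $Q\equiv0$ on $J$, and hence $Q_1\equiv0$ on $J$.

Equations (7.5) and (7.3) now read, on $J$,
$$Q_{12}+4\frac{w_1}{w}Q_2=-W,\qquad 5W=4Q_0-Q_{12}. \tag{7.7}$$
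At $\gamma(t_0)$ we obtain $Q_{12}=-W_*$, $Q_0=W_*$ and $Q_{21}=0$. Moreover $dQ\wedge dQ_2\,(X_1,X_0)=W_*^2\ne0$ there. So $\gamma(t_0)$ is a limit of points where $Q\ne0$ and $Q_2=0$. At those points (7.2) gives $Q_{02}=0$. Hence $\gamma(t_0)\in\Omega_0$.

By (7.7), $X_1(Q_2w^4)=-Ww^4$, so $Q_2w^4$ is strictly monotone on $J$. It tends to zero at every endpoint of $J$ in $I$, so $J$ has only one such endpoint. Finally, $X_1Q_2\ne0$ on $\Omega_0$. So an integral curve through a point of $\Omega_0$ lies in $\Omega_1$ immediately before and after that point. It follows that an integral curve meeting $\Omega$ lies in $\Omega_1$, except for at most one time at which it lies in $\Omega_0$. This proves the claim.

The fields $X_1,X_2$ and the vertical fields generate $TY$ under brackets. By Chow's theorem, $\Omega$ is a union of components of $Y$. It is non-empty and $B$-invariant, and $M$ is connected. So $\Omega=Y$. In particular, $W$ is continuous and nowhere zero on $Y$, and $dQ\ne0$ along $\{Q=0\}$.

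**Step 4: $Q$ has no zeros.** Suppose it has. We use $\bar M$, $\tau$ and $e_1$ from §5. The set $\{Q=0\}$ projects to a smooth closed surface $\Sigma\subset\bar M$. Put
$$h=Q_2\circ\tau,\qquad\Sigma'=\Sigma\cap\{h\ne0\}.$$
The set $\Sigma'$ is non-empty, because $dQ\wedge dQ_2\ne0$ on $\Omega_0$. It is transverse to $E^2$, and it is tangent to $E^1$ by (7.4).

Over $\Sigma'$ the function $Q_2$ is $N$-invariant. By their weights,
$$\mu=w^{-3}\,\omega^1\wedge\omega^0\qquad\text{and}\qquad\mathcal E=-\frac{Q_2}{W}X_1$$
descend to an area form and a vector field on $\Sigma'$. The total area is finite, because $\Sigma$ is compact and $W$ is continuous. We have $\mathcal E=-(h/(W\circ\tau))\,e_1$, so $|\mathcal Eh|\lesssim|h|$. A trajectory therefore stays in a compact subset of $\Sigma'$ during any bounded time interval. So $\mathcal E$ is complete on $\Sigma'$.

We compute its divergence. We have $\iota_{\mathcal E}\mu=g\,\omega^0$ with $g=-Q_2/(Ww^3)$. In a given fibre over $\Sigma'$, use $Z_1$ to choose a point where $w_1=0$. Equations (7.7) hold at all points over $\Sigma'$, and at this point they give $Q_{12}=-W$ and $Q_0=W$. The vectors $X_1$ and $X'=X_0-(Q_0/Q_2)X_2$ are tangent to $\{Q=0\}$, and
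$$d(g\,\omega^0)(X_1,X')=X_1g-g\,\frac{Q_0}{Q_2}=2w^{-3}=2\mu(X_1,X').$$
So $\mathcal L_{\mathcal E}\mu=2\mu$. A complete flow cannot multiply a finite, non-zero total area by $e^{2t}$. This contradiction shows that $M^\times=M$.

By Step 1, $Q_{12}=-Q_0\neq0$ on $Y_D$. Hence $O_{Q_{12}}=M$. By Lemma 3.2, $\Gamma$ acts properly on the compact manifold $M$, so $\Gamma$ is compact. ∎

## 8. Proofs of the main results

*Proof of Theorem A.* After interchanging $E^1$ and $E^2$ if necessary, we have $M^\times\ne\emptyset$. Suppose $\Gamma$ is not compact. By Proposition 5.1, $Q^*=0$ on $Y^\times$.

Let $O\subset M^\times$ be non-empty and open, and take $V$ and $C$ from Proposition 5.1. The lower bound $\alpha_k^{1/2}\beta_k^2$ is incompatible with the upper bound $\alpha_k^{1/4}\beta_k^2$ of Proposition 4.2. So $\mathfrak k_y\cap\mathfrak s\neq0$ for some $y\in V\subset\pi^{-1}(O)$.

Since $O$ is arbitrary, Proposition 6.1 applies. Proposition 7.1 then shows that $\Gamma$ is compact, a contradiction. This proves (1).

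For (2), consider the vector bundle $Y\times_B\mathbb R^3$, with its natural volume form. Average a Euclidean metric on it over $\Gamma$, and rescale the result to have determinant one. Each $y\in Y$ defines a basis of a fibre. By the Gram–Schmidt process, the points $y$ for which this basis is orthonormal form a smooth $\Gamma$-invariant principal subbundle. Its group is $B\cap\mathrm{SO}(3)\cong(\mathbb Z/2)^2$. ∎

**Remark 8.1.** The group $(\mathbb Z/2)^2$ cannot be made smaller in general. For the flag manifold, $Y=\mathrm{SL}(3,\mathbb R)$ is connected. Connectedness persists under small perturbations, since $Y/B^\circ$ is the bundle of orientations of $E^1$ and $E^2$. In a chart, replace $y''=0$ by $y''=F$, with $F$ small, non-zero and compactly supported. The resulting structure is non-flat. Since $Y$ is connected, the structure group of any reduction surjects onto $B/B^\circ\cong(\mathbb Z/2)^2$.

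*Proof of Corollary B.* On the reduction, $(\omega^0)^2+(\omega^1)^2+(\omega^2)^2$ descends to an invariant metric on $M$. The group $\Gamma$ acts freely on the reduction, which is a fourfold cover of $M$. So stabilizers have order at most four. Infinitesimal automorphisms are complete, so the non-zero ones have no zeros.

If $\dim\Gamma\ge3$, then all orbits of the identity component $\Gamma^\circ$ are open. So $\Gamma^\circ$ is transitive and three-dimensional. It is not a torus, since an invariant plane field on a torus is integrable. Hence it is $\mathrm{SU}(2)$ or $\mathrm{SO}(3)$. ∎

*Proof of Corollary C.* Let $S$ be the surface. On the closed connected manifold $\mathbb P(TS)$, the lifted geodesics and the fibres define a path structure. By Cartan's classical correspondence [IL, §8.6], it is flat exactly when $\nabla$ is projectively flat. Its automorphisms preserve the fibres, so they are precisely the lifts of projective transformations of $S$.

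By Theorem A, this group is compact. The connections projectively equivalent to $\nabla$ form an affine space over the one-forms on $S$. Averaging $\nabla$ over the group therefore gives an invariant connection in the same class. ∎

## References

[Er] J. W. Erickson, *Higher rank parabolic geometries with essential automorphisms and nonvanishing curvature*, arXiv:2202.08881.

[FMV1] E. Falbel, M. Mion-Mouton, J. M. Veloso, *Cartan connections and path structures with large automorphism groups*, arXiv:2105.02090.

[FMV2] E. Falbel, M. Mion-Mouton, J. M. Veloso, *Reductions of path structures and classification of homogeneous structures in dimension three*, arXiv:2406.11509.

[Fr] C. Frances, *Sur le groupe d'automorphismes des géométries paraboliques de rang 1*, Ann. Sci. École Norm. Sup. 40 (2007).

[FM] C. Frances, K. Melnick, *The Lorentzian Lichnerowicz conjecture for real-analytic, three-dimensional manifolds*, J. Reine Angew. Math. 803 (2023).

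[Gh] É. Ghys, *Flots d'Anosov dont les feuilletages stables sont différentiables*, Ann. Sci. École Norm. Sup. 20 (1987).

[IL] T. Ivey, J. M. Landsberg, *Cartan for Beginners*, Graduate Studies in Mathematics 61, AMS, 2003.

[Ko] S. Kobayashi, *Transformation Groups in Differential Geometry*, Springer, 1972.

[KT] B. Kruglikov, D. The, *Jet-determination of symmetries of parabolic geometries*, Math. Ann. 371 (2018).

[Ma] V. S. Matveev, *Proof of the projective Lichnerowicz–Obata conjecture*, J. Differential Geom. 75 (2007).

[Me] K. Melnick, *Rigidity of transformation groups in differential geometry*, arXiv:2009.13937.

[M1] M. Mion-Mouton, *Partially hyperbolic diffeomorphisms and Lagrangian contact structures*, arXiv:2002.10720.

[M2] M. Mion-Mouton, *Geometrical compactifications of geodesic flows and path structures*, arXiv:2112.02900.

[Mo] P. Mounoud, *Projective properties of Lorentzian surfaces*, arXiv:1610.01408.

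[vdD] L. van den Dries, *Tame Topology and O-minimal Structures*, Cambridge University Press, 1998.

[Yo] Y. Yomdin, *Volume growth and entropy*, Israel J. Math. 57 (1987).

[Ze] A. Zeghib, *On discrete projective transformation groups of Riemannian manifolds*, arXiv:1304.6812.
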